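\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\HH{{\mathcal H}}
\def\BB{{\mathcal B}}
\def\Sym{{\rm Sym}}
\def\tr{{\rm tr}}
\def\ddb{i\partial\bar\partial}
\def\eps{\varepsilon}
\def\pf{\noindent{\em Proof.} }
\def\qed{\hfill$\square$\medskip}

\title{Symmetric differentials on surfaces\\ and groups with rapid decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex projective variety with cotangent
bundle $\Omega_X$. A {\em symmetric differential} on $X$ is a holomorphic
section of $\Sym^m\Omega_X$ for some $m>0$. The bundle $\Omega_X$ is
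called {\em big} if the tautological line bundle on $\P(\Omega_X)$ is
big. A group will be called {\em linearly infinite} if it has a
finite-dimensional complex representation with infinite image.
The simplest symmetric differentials are the holomorphic 1-forms, and
nonzero ones exist exactly when $\pi_1(X)$ has infinite abelianization.
Esnault asked whether this has a nonabelian counterpart (see \cite{BKT}).

\begin{prob}\label{prob}
Suppose that $\pi_1(X)$ is infinite. Does $X$ carry a nonzero symmetric
differential?
\end{prob}

Brunebarbe, Klingler and Totaro \cite{BKT} proved that it does whenever
$\pi_1(X)$ has a finite-dimensional representation, over some field, with
infinite image. At the time this covered all known examples. Hu and Wu
\cite{HW} have since constructed surfaces whose fundamental groups are
infinite and have no nontrivial finite quotients, hence no nontrivial
linear representations. Thus even for surfaces the problem requires an
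argument that does not start from such a representation.

We give one under an analytic hypothesis on the group. A finitely
generated group has {\em subexponential decay} if, for functions
supported in its ball of radius $r$, the convolution norm exceeds the
$\ell^2$-norm by a factor at most $e^{o(r)}$ (cf.\ \cite{KPT}). This is
weaker than the rapid decay property of Haagerup and Jolissaint
\cite{Ha,Jo}. It holds for hyperbolic groups \cite{dlH}, cocompact
lattices in $\tilde A_2$-buildings \cite{RRS}, groups acting properly and
cocompactly on CAT(0) cube complexes \cite{CR}, mapping class groups
\cite{BM}, and all groups of subexponential growth.

Our main result (Theorem~\ref{thm:main}) is the following.
{\em If $X$ is a surface and a subgroup of finite index in $\pi_1(X)$
has an infinite quotient with subexponential decay, then $\Omega_X$ is
big or $\pi_1(X)$ is linearly infinite. In both cases $X$ has a nonzero
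symmetric differential.} In contrast to Bogomolov's criterion
$c_1^2>c_2$ for bigness \cite{Bo}, nothing is assumed about the Chern
numbers. This answers Problem~\ref{prob} for these surfaces. We do not
solve it for arbitrary groups or in higher dimension, and we have not
checked whether the groups of \cite{HW} satisfy our hypothesis.

The proof counts sections near the diagonal in a covering of $X\times X$,
in the manner of the weak Lefschetz theorems of Nori \cite{No} and
Napier--Ramachandran \cite{NR}. The sections are Poincar\'e series, as in
the work of Gromov \cite{Gr} and Koll\'ar \cite{Ko}. The main step is
Proposition~\ref{prop:count}, which bounds the number of twisted
symmetric differentials from below in terms of convolution norms. If
$\Omega_X$ is not big, it forces certain extremal functions on the
covering to be almost integrable. The method of Patterson and Sullivan
\cite{Pa,Su} then produces an equivariant holomorphic map to an
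$L^1$-space. For amenable quotients we use instead the equivariant map to
a Hilbert space due to Mok \cite{Mo} and Korevaar--Schoen \cite{KS}.
Finally, we show that a map of either kind forces bigness or an infinite
linear representation. Fibration theorems for maps to Hilbert spaces were
obtained earlier by Mok \cite{Mo2}.

\section{Preliminaries}

From now on $X$ is a surface, $\pi$ is its fundamental group and
$\tilde X$ its universal covering. The curvature of a Hermitian line
bundle $A$ is $\Theta(A)=-\ddb\log|e|^2$, where $e$ is a local
holomorphic frame. We fix an ample line bundle $L_0$ on $X$ whose
curvature $\omega_0$ is a K\"ahler form, and use $\omega_0$ to measure
lengths and volumes. Bundles and metrics are pulled back to coverings
without change of notation. The letters $c,C$ denote positive constants.

For a finitely generated group $Q$, let $|\gamma|$ be the word length,
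$B_r$ the ball of radius $r$, and $\lambda$ the left regular
representation. Subexponential decay means that for every $\eps>0$ there
is a constant $C_\eps$ such that
$$
\|\lambda(f)\|\le C_\eps e^{\eps r}\|f\|_{\ell^2}
$$
for all $r$ and all functions $f$ supported in $B_r$.

For a line bundle $A$ on $X$ put
$$
N_A(t)=\sum_{0\le m<t}h^0(X,\Sym^m\Omega_X\otimes A).
$$

\begin{lemm}\label{lemm:notbig}
If $\Omega_X$ is not big, then $N_A(t)=O(t^3)$.
\end{lemm}

\pf
Let $\xi$ be the tautological class on the threefold $\P(\Omega_X)$, so
that $H^0(m\xi+A)=H^0(X,\Sym^m\Omega_X\otimes A)$. Choose a smooth
surface $H\subset\P(\Omega_X)$ with $H-A$ ample. If $m\xi+A-H$ were
effective, $m\xi$ would be big. So $H^0(m\xi+A)$ injects into
$H^0(H,(m\xi+A)|_H)$, which has dimension $O(m^2)$. \qed

We use the $L^2$-estimates of H\"ormander in the following form.

\begin{thm}[Demailly \cite{De}]\label{thm:dbar}
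Let $(Y,\eta)$ be a complete K\"ahler manifold, $A$ a Hermitian line
bundle on $Y$, and $\varphi$ a function which is locally the sum of a
smooth and a plurisubharmonic function. Suppose that
$\Theta(A)+{\rm Ric}(\eta)+\ddb\varphi\ge\eta$. Then every
$\bar\partial$-closed $A$-valued $(0,1)$-form $g$ with
$\int|g|^2e^{-\varphi}<\infty$ equals $\bar\partial v$ for some $v$ with
$$
\int_Y|v|^2e^{-\varphi}\le\int_Y|g|^2e^{-\varphi}.
$$
The solution of minimal norm depends linearly on $g$.
\end{thm}

Coverings which are swept out by compact curves are easily dealt with.

\begin{prop}\label{prop:curves}
Let $M\to X$ be a connected Galois covering with infinite group $Q$. If
every point of $M$ lies on a compact curve, then $\pi$ is linearly
infinite.
\end{prop}

\pf
By the theorem of Campana \cite{Ca} and Koll\'ar \cite[Ch.~3]{Ko}, there
is an almost holomorphic map $X\dashrightarrow B$ with connected fibers
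whose fiber through a very general point is the largest irreducible
subvariety through that point which is the image of a compact irreducible
subvariety of $M$. Here $\dim B<2$ by assumption, and $\dim B>0$ because
$M$ is not compact. So the map is a fibration over a curve, and the
fundamental group of a general fiber $F$ has finite image in $Q$. In the
exact sequence
$$
\pi_1(F)\to\pi\to\pi_1^{\rm orb}(B)\to1
$$
the last group is therefore infinite. It acts faithfully on the orbifold
universal covering of $B$, which is $\C$ or the disc, and so it embeds in
${\rm PGL}_2(\C)$. \qed

\section{Construction}\label{sect:construction}

Let $M\to X$ be a connected Galois covering with infinite group $Q$, and
let $o\in M$ be a point which lies on no compact curve. For a line bundle
pulled back from $X$, the fibers along a $Q$-orbit are canonically
identified. The next lemma is proved in Section~\ref{sect:peak}.

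\begin{lemm}\label{lemm:L}
Some positive power $L$ of $L_0$ has the following properties.
\begin{enumerate}
\item There is an integrable holomorphic section $\sigma$ of $L$ on $M$
with $|\sigma(o)|=1$ and $\sum_{\gamma\ne1}|\sigma(\gamma o)|\le1/2$.
\item The Hilbert space $\HH$ of square integrable holomorphic sections
of $L$ on $M$ generates the jets of every order at $o$.
\end{enumerate}
\end{lemm}

Fix $L$ and $\sigma$, and put $N(t)=N_{L^2}(t)$. By the mean value
inequality, the series $\sum_\gamma|\sigma(\gamma x)|$ converges locally
uniformly and is bounded by a constant $\kappa\ge1$. To $h\in\HH$ we
attach the Poincar\'e series
$$
S_h(x,y)=\sum_{\gamma\in Q}\sigma(\gamma^{-1}x)\otimes h(\gamma^{-1}y).
$$
It is a holomorphic section of $L\boxtimes L$ on $M\times M$, invariant
under the diagonal action of $Q$. For fixed $x$ it belongs to
$L_x\otimes\HH$, and $\|S_h(x,\cdot)\|\le\kappa\|h\|$.

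Let $Q$ act on $\HH$ by $(\gamma h)(y)=h(\gamma^{-1}y)$. Trivialize $L_o$
by $\sigma(o)$ and put $Uh=S_h(o,\cdot)$. Then $\|U-1\|\le1/2$. Hence $U$
is invertible, and
\begin{equation}\label{eq:U}
\|h\|\le2\|Uh\|,\qquad S_h(\gamma o,\cdot)=\gamma Uh.
\end{equation}

For an integer $t\ge1$ define
$$
b_t(x)=\sup\{|f(x)|\,:\,f\in H^0(M,L),\ |f|\le1,\ {\rm ord}_of\ge t\}
$$
and
$$
E_t=\{\gamma\in Q\,:\,b_t(\gamma o)\le1/(4\kappa)\}.
$$
The sets $E_t$ increase with $t$. They record where vanishing to order
$t$ at $o$ forces a bounded section to be small.

\begin{prop}\label{prop:count}
For every nonempty finite set $E\subset E_t$ we have
$$
N(2t)\ \ge\ \frac{t^2}{4}\cdot\frac{|E|^2}{\|\lambda(1_E)\|^2}.
$$
\end{prop}

\pf
If $S_h$ vanishes to order at least $m$ along the diagonal, its term of
order $m$ is a $Q$-invariant section of $\Sym^m\Omega_M\otimes L^2$, that
is, a section on $X$. So the closed subspace
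$$
\HH'=\{h\in\HH\,:\,S_h\mbox{ vanishes to order at least $2t$ along the
diagonal}\}
$$
has codimension at most $N(2t)$. Let $R$ be the orthogonal projection
onto $(U\HH')^\perp$. Its rank is at most $N(2t)$.

Let $J\subset\HH$ be the orthogonal complement of the sections vanishing
to order at least $t$ at $o$, and let $P$ be the orthogonal projection
onto $J$. By Lemma~\ref{lemm:L}, $d:=\dim J=t(t+1)/2$. For $j\in J$ the
functional $\langle\cdot,j\rangle$ is a linear combination of derivatives
of order less than $t$ at $o$. Therefore, for $h\in\HH'$, the holomorphic
section
$$
f(x)=\langle S_h(x,\cdot),j\rangle
$$
of $L$ vanishes to order at least $t$ at $o$. Moreover,
$|f|\le\kappa\|h\|\|j\|$. For $\gamma\in E_t$ we conclude that
$|f(\gamma o)|\le\|h\|\|j\|/4$. By (\ref{eq:U}) this says that
$$
\|P\gamma Uh\|\le\tfrac14\|h\|\le\tfrac12\|Uh\|\qquad(h\in\HH').
$$
In other words, the projection $P_\gamma=\gamma^{-1}P\gamma$ satisfies
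$\|P_\gamma(1-R)\|\le1/2$. Since $P_\gamma$ has rank $d$,
$$
\tr(P_\gamma R)=d-\|P_\gamma(1-R)\|_{\rm HS}^2\ge\tfrac34d,
$$
where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.

The representation $\HH$ is contained in
$L^2(M,L)\simeq\ell^2(Q)\otimes L^2(X,L)$. The tensor product of
$\lambda$ with any unitary representation is a multiple of $\lambda$
(Fell's absorption principle). Hence the action of $Q$ by conjugation on
the Hilbert--Schmidt operators on $\HH$ is contained in a multiple of
$\lambda$, and
$$
\Big\|\sum_{\gamma\in E}P_\gamma\Big\|_{\rm HS}
\le\|\lambda(1_E)\|\,\|P\|_{\rm HS}=\|\lambda(1_E)\|\sqrt d.
$$
The Cauchy--Schwarz inequality now gives
$$
\tfrac34|E|\,d\le\sum_{\gamma\in E}\tr(P_\gamma R)
\le\|\lambda(1_E)\|\sqrt{d\,N(2t)}.
$$
It remains to square and to note that $9d/16\ge t^2/4$. \qed

\begin{coro}\label{coro:thin}
Suppose that $\Omega_X$ is not big and that $Q$ has subexponential decay.
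Then for every $\eps>0$ there is a constant $C_\eps$ such that
\begin{equation}\label{eq:thin}
|E_t\cap B_r|\le C_\eps e^{\eps r}t\qquad\mbox{for all $t$ and $r$.}
\end{equation}
\end{coro}

\pf
Take $E=E_t\cap B_r$. Then
$\|\lambda(1_E)\|^2\le C'_\eps e^{\eps r}|E|$, while $N(2t)=O(t^3)$ by
Lemma~\ref{lemm:notbig}. \qed

The point of (\ref{eq:thin}) is that it is linear in $t$. We will see
that for a nonamenable group this is possible only if $M$ carries
nonconstant positive pluriharmonic functions.

\section{Details and proofs}

\subsection{Peak sections and jets}\label{sect:peak}

We prove Lemma~\ref{lemm:L}. Statements of this type are familiar from
the work of Koll\'ar \cite{Ko} and Takayama \cite{Ta}.

\begin{lemm}\label{lemm:peak}
For all large $k$ and every $x\in M$ there is a holomorphic section
$\sigma$ of $L_0^k$ on $M$, integrable and square integrable, with
$|\sigma(x)|=1$ and $\sum_{\gamma\ne1}|\sigma(\gamma x)|\le1/2$.
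\end{lemm}

\pf
We may take $x$ in a fixed compact set which maps onto $X$. All constants
below are then independent of $x$ and $k$. Let $\chi_0\ge0$ be a smooth
compactly supported function whose $Q$-translates sum to 1, and put
$\rho(y)=\sum_\gamma|\gamma|\,\chi_0(\gamma^{-1}y)$. The first and second
derivatives of $\rho$ are bounded, and $\rho(\gamma x)=|\gamma|+O(1)$.
Fix $\alpha$ with $\sum_\gamma e^{-\alpha|\gamma|/2}<\infty$.

On a small coordinate ball about $x$, disjoint from its translates,
choose a frame $e$ of $L_0$ with $|e(x)|=1$ and $|e|\le e^{-c|z|^2}$. Let
$\chi$ be a cutoff function supported in this ball and equal to 1 on the
ball of half the radius. For large $k$, Theorem~\ref{thm:dbar} with
$\varphi=-\alpha\rho$ gives $v$ such that
$$
\bar\partial v=\bar\partial(\chi e^k),\qquad
\int_M|v|^2e^{\alpha\rho}\le Ce^{-ck}.
$$
In particular $v$ is square integrable and, by Cauchy--Schwarz,
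integrable. It is holomorphic on a ball of fixed radius about each point
$\gamma x$. The mean value inequality on balls of radius $k^{-1/2}$ gives
$|v(\gamma x)|^2\le Ck^2e^{-ck}e^{-\alpha|\gamma|}$. So for large $k$ a
constant multiple of $\chi e^k-v$ has the required properties. \qed

\noindent{\em Proof of Lemma~\ref{lemm:L}.}
Take $k$ so large that Lemma~\ref{lemm:peak} applies to $k$ and $2k$, and
that $k\omega_0+{\rm Ric}(\omega_0)\ge\omega_0$. Then $L=L_0^{2k}$ has
the first property.

Let $\HH_0$ be the space of square integrable holomorphic sections of
$L_0^k$ on $M$. Its elements are bounded and tend to zero at infinity, by
the mean value inequality. Thus the evaluation functionals $e_x$ on
$\HH_0$ tend weakly to zero as $x\to\infty$. On the other hand,
$\|e_x\|$ is lower semicontinuous, $Q$-invariant, and positive by
Lemma~\ref{lemm:peak}. So it is bounded below by a positive constant.

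Let $W\subset\HH_0$ consist of the sections vanishing to order at least
$t+2$ at $o$. If $x$ is a base point of $W$, then $e_x$ lies in the
finite-dimensional annihilator of $W$, where weak convergence implies
convergence in norm. Hence the base locus of $W$ is compact. As no
compact curve passes through $o$, this point is isolated in the base
locus. Choose $h_1,\dots,h_l\in W$ having $o$ as an isolated common zero,
and put $\varphi=\log\sum|h_i|^2$. This function is bounded above, and
$\ddb\varphi\ge-k\omega_0$.

Let $f$ be a germ of a section of $L$ at $o$. Take a cutoff function
$\chi$, equal to 1 near $o$, whose support lies in the domain of $f$ and
contains no other common zero of the $h_i$. By Theorem~\ref{thm:dbar}
there is a solution of $\bar\partial v=\bar\partial(\chi f)$ with
$\int|v|^2e^{-\varphi}<\infty$. Then $\chi f-v\in\HH$. Near $o$ we have
$e^{-\varphi}\ge c|z|^{-2t-4}$, so $v$ vanishes there to order greater
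than $t$. Thus $\chi f-v$ has the same $t$-jet as $f$. \qed

\subsection{Extremal functions}

We keep the notation of Section~\ref{sect:construction} and put
$\omega=\Theta(L)$. For $\delta\ge0$ let ${\cal C}_\delta$ be the cone of
functions $v\ge0$ in $L^1_{\rm loc}(M)$ such that
$$
\ddb v\le\delta\,v\,\omega
$$
in the sense of currents. It is closed and $Q$-invariant. Fix a
relatively compact ball $D$ about $o$ and put $\ell(v)=\int_Dv$.

Taking traces, we see that the elements of ${\cal C}_1$ are nonnegative
supersolutions of a fixed elliptic equation $\Delta v=2v$. We use two
standard facts about them. The first is the weak Harnack inequality: for
every compact set $K\subset M$,
\begin{equation}\label{eq:harnack}
\int_Kv\le C_K\,v(x)\qquad(v\in{\cal C}_1,\ x\in K),
\end{equation}
where $v$ is taken lower semicontinuous. In particular $\ell(v)>0$ unless
$v=0$. The second is that
$$
\BB=\{v\in{\cal C}_1\,:\,\ell(v)=1\}
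$$
is compact in $L^1_{\rm loc}$. Indeed, by (\ref{eq:harnack}) the
functions $v\in\BB$ and the positive measures $2v-\Delta v$ have locally
uniformly bounded mass, so that $\BB$ is bounded in $W^{1,1}_{\rm loc}$.

\begin{lemm}\label{lemm:u}
Suppose that (\ref{eq:thin}) holds. Then for every integer $a\ge1$ there
is a nonzero function $u\in{\cal C}_{1/a}$ such that
$$
\sum_{\gamma\in Q}e^{-|\gamma|/a}\,\ell(u\circ\gamma)<\infty.
$$
\end{lemm}

\pf
The sections defining $b_t$ are equicontinuous. So $b_t$ is continuous,
and $\ddb\log b_t^2\ge-\omega$. For $t\ge a$ put
$$
v_t=\min\Big\{1,\ \frac{a-\log b_t^2}{t}\Big\}.
$$
This is a continuous function with $v_t\ge a/t$ and
$\ddb v_t\le\omega/t$. Let
$$
u_k=\min\{v_a,\dots,v_k\},\qquad u=\inf_ku_k.
$$
Near a point $x$, the function $u_k$ is the minimum of those $v_t$ for
which $v_t(x)=u_k(x)$. For these indices $1/t\le u_k(x)/a$. Hence
$\ddb u_k\le a^{-1}u_k(x)\,\omega$ near $x$. By continuity of $u_k$ it
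follows that $u_k\in{\cal C}_{1/a}$, and in the limit
$u\in{\cal C}_{1/a}$.

By the Schwarz lemma, $b_t^2\le e^{-t}$ on a neighborhood of $o$ which is
independent of $t$. There $u=1$, so $u\ne0$. Applying
(\ref{eq:harnack}) to $u_k\circ\gamma$ and letting $k\to\infty$, we get
$\ell(u\circ\gamma)\le Cu(\gamma o)$.

If $t\ge a$ and $\gamma\notin E_t$, then
$u(\gamma o)\le(a+2\log4\kappa)/t$. In particular $u(\gamma o)=0$ if
$\gamma$ lies in none of the sets $E_t$. Sorting the other elements by
the first set $E_{2^ja}$ which contains them, we find
$$
\sum_{\gamma\in B_r}u(\gamma o)\le|E_a\cap B_r|
+\sum_{j\ge0}\frac{a+2\log4\kappa}{2^ja}\,|E_{2^{j+1}a}\cap B_r|.
$$
For the $O(1+r)$ indices with $2^j\le|B_r|$ we use (\ref{eq:thin}). For
the others we bound the cardinality by $|B_r|$, so that their total
contribution is bounded. The sum is therefore at most
$C_{a,\eps}(1+r)e^{\eps r}$. Taking $\eps<1/a$ finishes the proof. \qed

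\subsection{Equivariant maps}

Let $V$ be a complex Banach space and $\tau$ a representation of $\pi$ by
linear isometries of $V$. A holomorphic map $F:\tilde X\to V$ is
{\em equivariant} if
$$
F(gx)-F(gy)=\tau(g)\big(F(x)-F(y)\big)\qquad(g\in\pi,\ x,y\in\tilde X).
$$
We call $F$ {\em admissible} if it is nonconstant, equivariant, and of
one of two types:
\begin{enumerate}
\item $V=L^1(\nu)$ for a probability measure $\nu$ on a compact metric
space, and $F(x)$ is a function $v\mapsto f_v(x)$ which is continuous in
$(v,x)$ and holomorphic in $x$;
\item $V$ is a Hilbert space.
\end{enumerate}

\begin{prop}\label{prop:L1}
If (\ref{eq:thin}) holds and $Q$ is not amenable, then there is an
admissible map of the first type.
\end{prop}

\pf
The group $Q$ acts continuously on $\BB$ from the right by
$v\cdot g=(v\circ g)/\ell(v\circ g)$. Given $a$, take $u$ from
Lemma~\ref{lemm:u}, normalized by $\ell(u)=1$. Let $p_a$ be the
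probability measure on $Q$ proportional to
$e^{-|\gamma|/a}\ell(u\circ\gamma)$, and let $\nu_a$ be its image on
$\BB$ under $\gamma\mapsto u\cdot\gamma$. For $g\in Q$ we have
\begin{equation}\label{eq:ratio}
e^{-|g|/a}\le
\frac{p_a(\gamma)\,\ell((u\cdot\gamma)\circ g)}{p_a(\gamma g)}
\le e^{|g|/a}.
\end{equation}
Let $\nu$ be a weak limit of the measures $\nu_a$ along a sequence
$a\to\infty$. It is supported in $\BB\cap{\cal C}_0$. By
(\ref{eq:ratio}), every continuous function $\phi$ on $\BB$ satisfies
\begin{equation}\label{eq:conformal}
\int\ell(v\circ g)\,\phi(v\cdot g)\,d\nu(v)=\int\phi\,d\nu.
\end{equation}
So the support of $\nu$ is invariant, and
$(\tau(g)\phi)(v)=\ell(v\circ g)\phi(v\cdot g)$ defines an isometric
representation of $Q$, hence of $\pi$, on $L^1(\nu)$.

Apply (\ref{eq:conformal}) to linear functionals $\phi$. It shows that
the barycenter $\bar v=\int v\,d\nu(v)$ is $Q$-invariant, so that it
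descends to $X$. The current $-\ddb\bar v$ on $X$ is positive and exact,
and therefore zero. It is an average of the positive currents $-\ddb v$,
which depend continuously on $v$. Hence every $v$ in the support of $\nu$
is pluriharmonic.

We claim that some such $v$ is nonconstant. Otherwise
$\int|\ell(v\circ g)-1|\,d\nu_a\to0$ for every $g$. Together with
(\ref{eq:ratio}) this gives
$\sum_\gamma|p_a(\gamma g)-p_a(\gamma)|\to0$, and $Q$ is amenable by
Reiter's criterion.

Fix $x_0\in\tilde X$. For $v$ in the support of $\nu$, let $f_v$ be the
holomorphic function on $\tilde X$ with real part $v$ and with
${\rm Im}\,f_v(x_0)=0$. Convergence of pluriharmonic functions in
$L^1_{\rm loc}$ implies locally uniform convergence of all derivatives,
so $f_v(x)$ is continuous in $(v,x)$. For $g\in\pi$, the functions
$f_v\circ g$ and $\ell(v\circ g)f_{v\cdot g}$ have the same real part,
and so differ by a constant. Thus $F(x)=(v\mapsto f_v(x))$ is
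equivariant. It is nonconstant by the claim and by continuity in $v$.
\qed

\begin{prop}[Mok, Korevaar--Schoen]\label{prop:L2}
If $\pi$ has an infinite amenable quotient, then there is an admissible
map of the second type.
\end{prop}

\pf
The group $\pi$ does not have property (T). By \cite{Mo,KS}, there is
then a unitary representation of $\pi$ and a nonzero harmonic 1-form on
$X$ with values in the associated flat Hilbert bundle. By the K\"ahler
identities its components of types $(1,0)$ and $(0,1)$ are harmonic,
hence closed. Passing to the conjugate representation if necessary, we
obtain a nonzero closed holomorphic 1-form. Its primitive on $\tilde X$
is the required map. \qed

\subsection{A criterion for bigness}

Let $Z=(\tilde X\times\tilde X)/\pi$, the quotient by the diagonal
action. It is a connected covering of $X\times X$, and so a complete
K\"ahler manifold. The diagonal gives a compact submanifold $X\subset Z$
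with conormal bundle $\Omega_X$.

\begin{lemm}\label{lemm:psh}
If $Z$ carries a continuous plurisubharmonic function $\psi$ which is
strictly plurisubharmonic near some point, then $\Omega_X$ is big.
\end{lemm}

\pf
Let $A$ be a power of $L_0$ with
$\Theta(A)+{\rm Ric}(\omega_0)\ge\omega_0$. Choose a coordinate ball
$\{|w|<3\}\subset Z$ on which $\psi$ is strictly plurisubharmonic and
$A\boxtimes A$ is trivialized. Let $\chi$ be a cutoff function supported
in $\{|w|<2\}$ and equal to 1 on $\{|w|\le1\}$. For large $C_0$ the
function $\varphi=C_0\psi+\chi\log|w|^2$ is plurisubharmonic on $Z$.

For a polynomial $p(w)$ of degree at most $t$, where $t\ge1$, put
$\|p\|=\sup_{|w|\le1}|p|$. Let $v$ be the minimal solution of
$\bar\partial v=p\,\bar\partial\chi$ for the weight $(t+4)\varphi$, and
put $s_p=\chi p-v$. This is a holomorphic section of $A\boxtimes A$ on
$Z$ which depends linearly on $p$. Its Taylor polynomial of degree $t$ at
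$w=0$ is $p$, because $|v|^2|w|^{-2t-8}$ is locally integrable. By
Cauchy's estimates,
$$
\|p\|\le C(t+1)\sup_{|w|\le1}|s_p|.
$$
We have $|p|\le2^t\|p\|$ on $\{|w|\le2\}$. The function $\varphi$ is
bounded on the support of $\bar\partial\chi$ and locally bounded above.
So Theorem~\ref{thm:dbar} and the mean value inequality give, for every
compact set $K$,
$$
\sup_K|s_p|\le C_K^{\,t}\,\|p\|.
$$

Fix a point $z\in X\subset Z$. There are a compact set $K$ and constants
$c,C$ such that every holomorphic section $s$ of $A\boxtimes A$ vanishing
to order at least $m$ at $z$ satisfies
$$
\sup_{|w|\le1}|s|\le Ce^{-cm}\sup_K|s|.
$$
This follows from the Schwarz lemma near $z$ and the three circles
theorem, applied along finitely many chains of balls.

Combining the three inequalities, we find an integer $C_1$, independent
of $t$, such that for $p\ne0$ the section $s_p$ vanishes to order less
than $C_1t$ along $X$. Filtering the space of these sections by their
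order along $X$, we get
$$
N_{A^2}(C_1t)\ge\binom{t+4}{4}.
$$
By Lemma~\ref{lemm:notbig}, $\Omega_X$ is big. \qed

\subsection{Maps to Riemann surfaces}

\begin{lemm}\label{lemm:rankone}
Let ${\cal A}$ be a $\pi$-invariant vector space of holomorphic functions
on $\tilde X$, not all constant, such that $df\wedge df'=0$ for all
$f,f'\in{\cal A}$. Then $\pi$ has a representation in ${\rm PGL}_2(\C)$
with infinite image.
\end{lemm}

\pf
The differentials of the functions in ${\cal A}$ define a
$\pi$-invariant holomorphic foliation with discrete singular set. The
complement $Y\subset\tilde X$ of this set is simply connected. On a small
foliation chart every $f\in{\cal A}$ is a function of the transverse
coordinate alone.

For $x,y\in Y$ write $x\sim y$ if there are holomorphic germs
$\alpha,\beta:(\C,0)\to Y$, not contained in leaves, such that
$\alpha(0)=x$, $\beta(0)=y$ and $f\circ\alpha=f\circ\beta$ for all
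$f\in{\cal A}$. This is an equivalence relation, since two nonconstant
germs through the same point of a transverse disc agree after nonconstant
reparametrizations. Let $\Sigma$ be the quotient. We check that it is a
Riemann surface.

The map $Y\to\Sigma$ is open, because $\alpha(s)\sim\beta(s)$ for small
$s$ and the transverse components of $\alpha$ and $\beta$ are open maps.
In a product of two transverse discs, the equations $f(z)=f(z')$,
$f\in{\cal A}$, define an analytic set of dimension at most one which
contains no horizontal or vertical curve. The graph of $\sim$ is the
union of its one-dimensional components, and so is closed. Hence $\Sigma$
is Hausdorff.

On a small transverse disc we can write a nonconstant function of
${\cal A}$ as a constant plus $z^k$. Let $\mu_d$ be the group of those
$k$-th roots of unity $\zeta$ for which $f(\zeta z)=f(z)$ for all
$f\in{\cal A}$. If two germs $\alpha,\beta$ in this disc are as in the
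definition of $\sim$, then $\beta=\zeta\alpha$ with $\zeta^k=1$, and
$\zeta\in\mu_d$ by the identity theorem. So the equivalence classes in
the disc are the orbits of $\mu_d$, and $z^d$ is a chart on $\Sigma$. The
transition maps are continuous and holomorphic off a discrete set, hence
holomorphic.

The group $\pi$ acts on $\Sigma$, and every $f\in{\cal A}$ factors
through the equivariant holomorphic map $Y\to\Sigma$. Since $Y$ is simply
connected, this map lifts to the universal covering $\tilde\Sigma$,
equivariantly for a homomorphism
$\pi\to{\rm Aut}(\tilde\Sigma)\subset{\rm PGL}_2(\C)$. If the image were
finite, all functions in ${\cal A}$ would descend to a finite covering of
$X$ and would be constant. \qed

\begin{prop}\label{prop:admissible}
If there is an admissible map $F:\tilde X\to V$, then $\Omega_X$ is big
or $\pi$ is linearly infinite.
\end{prop}

\pf
If $dF$ has rank at most one everywhere, apply Lemma~\ref{lemm:rankone}
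to the space spanned by the constants and the functions $l\circ F$,
$l\in V^*$. So assume that $dF$ is injective on a dense open set. For $x$
in this set let $T_x\subset V$ be the image of $dF$ at $x$. These are
planes, and $T_{gx}=\tau(g)T_x$.

Suppose first that $T_x\cap T_y=0$ for some $x,y$. Then the differential
of $G(x,y)=F(x)-F(y)$ is injective at this point. Put $\psi=\|G\|$ for
the first type and $\psi=\|G\|^2$ for the second. This is a continuous
plurisubharmonic function, and it descends to $Z$ by equivariance. For
the second type its Levi form is $\xi\mapsto\|dG(\xi)\|^2$, which is
positive definite at $(x,y)$. For the first type, the functions
$G_v=f_v(x)-f_v(y)$ are bounded near this point by a constant $C$
independent of $v$. Since $|z|-|z|^2/(4C)$ is subharmonic for $|z|<C$, we
have there
$$
\ddb\psi\ge\frac1{4C}\int i\,dG_v\wedge d\bar G_v\,d\nu(v).
$$
The right side is continuous and positive definite at $(x,y)$. In both
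cases $\Omega_X$ is big by Lemma~\ref{lemm:psh}.

Now suppose that any two planes $T_x,T_y$ meet nontrivially. Projective
lines which meet pairwise either lie in one plane or pass through one
point. So either the $T_x$ span a space $W$ of dimension at most three,
or their common intersection is a line $W_0$. These subspaces are
$\pi$-invariant.

In the first case fix $x_0\in\tilde X$. The map $F-F(x_0)$ takes values
in $W$ and intertwines the deck transformations with the affine action
$$
g\cdot w=\tau(g)w+F(gx_0)-F(x_0).
$$
If this action had finite image, $F$ would descend to a finite covering
of $X$ and would be constant. Since the affine group of $W$ is linear,
$\pi$ is linearly infinite.

In the second case the map $\tilde X\to V/W_0$ has generic rank one. We
apply Lemma~\ref{lemm:rankone} to the constants and the functions
$l\circ F$ with $l|_{W_0}=0$. \qed

\subsection{Symmetric differentials}

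\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective surface. Suppose that a subgroup
of finite index in $\pi_1(X)$ has an infinite quotient $Q$ with
subexponential decay. Then $\Omega_X$ is big or $\pi_1(X)$ is linearly
infinite. In particular,
$$
H^0(X,\Sym^m\Omega_X)\ne0\qquad\mbox{for some }m>0.
$$
\end{thm}

\pf
Bigness of the cotangent bundle descends along finite \'etale coverings,
and a representation with infinite image can be induced from a subgroup
of finite index. So we may assume that $Q$ is a quotient of $\pi$. Let
$M$ be the corresponding covering, and suppose that $\Omega_X$ is not
big.

By Proposition~\ref{prop:curves} we may assume that some point $o\in M$
lies on no compact curve. If $Q$ is not amenable, an admissible map
exists by Corollary~\ref{coro:thin} and Proposition~\ref{prop:L1}. If $Q$
is amenable, one exists by Proposition~\ref{prop:L2}. By
Proposition~\ref{prop:admissible}, $\pi$ is linearly infinite.

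The last assertion is clear when $\Omega_X$ is big. When $\pi_1(X)$ is
linearly infinite, it is the theorem of \cite{BKT} quoted in the
introduction. \qed

\begin{rem}
{\rm The decay hypothesis is used only in Corollary~\ref{coro:thin};
Proposition~\ref{prop:count} holds for every group. The dimension enters
at the same place, as well as in Proposition~\ref{prop:admissible}. In
dimension $n$ the corresponding count compares $t^{2n-1}$ with $t^n$, and
gives $t^{n-1}$ in place of $t$ in (\ref{eq:thin}). For $n\ge3$ this is
too weak for the proof of Lemma~\ref{lemm:u}.}
\end{rem}

\end{document}
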